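\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newtheoremstyle{Restated}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ #3}}
\theoremstyle{Restated}
\newtheorem{reptheorem}{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\an}{{\downarrow}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pet}{pet}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Radon--Nikod\'ym property and strict convexity]
{The Radon--Nikod\'ym property does not imply the existence of a strictly convex norm}
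\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B03, 46B22, 46B26, 03E02, 03E75}

\begin{abstract}
We construct in ZFC a Banach space with the Radon--Nikod\'ym property which has no equivalent strictly convex norm. This answers in the negative the question whether that property implies the existence of an equivalent locally uniformly rotund norm. The space is $\sigma$-fragmentable, but it has no equivalent Kadec norm, and its weak and norm Borel structures differ.

The example can have density continuum. Using a coloring theorem of Shelah we also obtain examples of arbitrarily large density whose duals have the Radon--Nikod\'ym property as well. The spaces are built over partial orders in which a point may have infinitely many parents, while every increasing chain is finite.
\end{abstract}

\maketitle

\section{Introduction}

The attempts to carry the structure theory of separable Banach spaces over to large densities have left the following two questions. The first goes back to the 1970s and the second to the work of Jayne, Namioka and Rogers (see \cite{DU,JNR,DGZ,Zizler,MOTV}).
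\vskip 6pt
\begin{enumerate}
\item[(A)] {\it Does every Banach space with the Radon--Nikod\'ym property have an equivalent locally uniformly rotund norm, or at least an equivalent strictly convex norm?}
\vskip 6pt
\item[(B)] {\it Does every $\sigma$-fragmentable Banach space have an equivalent Kadec norm?}
\end{enumerate}
\vskip 6pt
A Banach space has the Radon--Nikod\'ym property (RNP) if and only if every uniformly bounded martingale with values in it, adapted to finite $\sigma$-algebras, converges in mean. Equivalently, each of its nonempty bounded subsets has slices of arbitrarily small diameter. The dual $X^*$ has the RNP if and only if every separable subspace of $X$ has a separable dual, and then $X$ is called an Asplund space (\cite{DU,DGZ}). The other notions are as follows.

\begin{definition}
Let $X$ be a Banach space. Its norm is called
\begin{enumerate}
\item strictly convex, if the unit sphere contains no nontrivial segment,
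\item Kadec, if the weak and the norm topologies agree on the unit sphere, and Kadec--Klee, if they have the same convergent sequences there,
\item locally uniformly rotund (LUR), if $\|u_n-u\|\to0$ whenever $\|u_n\|=\|u\|=1$ and $\|u_n+u\|\to2$.
\end{enumerate}
$X$ is $\sigma$-fragmentable if for every $\varepsilon>0$ it is a union of countably many sets $X_n$ such that every nonempty subset of any $X_n$ has a nonempty relatively weakly open subset of diameter less than $\varepsilon$.
\end{definition}

LUR norms are strictly convex and Kadec. Spaces with a Kadec norm are $\sigma$-fragmentable (\cite{JNR}), and clearly so are spaces with the RNP.

The classical way to renorm a large space, used by Troyanski \cite{Troyanski} for weakly compactly generated spaces, is to decompose it into smaller complemented pieces. In general there are no such pieces. Assuming the generalized continuum hypothesis, Koszmider, Shelah and \'Swi\c etek \cite{KSS} constructed indecomposable Banach spaces of arbitrarily large density. Dual spaces behave better. Those of density above the continuum are decomposable (\cite{HeMa}), and those with the RNP have a projectional resolution of the identity (\cite{FG}). Plichko and Yost \cite{PY} showed that the RNP alone does not give even the separable complementation property. Question (A) asks whether the RNP nevertheless gives the geometric consequences of decompositions. It is known to do so in several cases:

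\begin{theorem}[\cite{FG,DGL,Lancien,MOTV00}]\label{known}
A Banach space $X$ with the RNP has an equivalent LUR norm provided that one of the following holds:
\begin{itemize}
\item $X$ is a dual space,
\item $X$ is a Banach lattice,
\item the dentability index of $X$ is countable,
\item $X$ has an equivalent Kadec norm.
\end{itemize}
\end{theorem}

In particular, the RNP of $X^{**}$ is enough to renorm $X$. The RNP of $X^*$ is not enough, since Haydon \cite{Haydon90} found an Asplund space with no strictly convex norm. His example contains $c_0$, and so do the earlier spaces without such norms studied in \cite{Day,Partington,Bourgain}. This leaves an intermediate question:
\vskip 6pt
\begin{enumerate}
\item[(C)] {\it Does $X$ have an equivalent strictly convex norm if both $X$ and $X^*$ have the Radon--Nikod\'ym property?}
\end{enumerate}
\vskip 6pt
To our knowledge the three questions have remained open. We answer all of them in the negative, with no additional set-theoretic assumptions.

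\begin{theorem}\label{main}
There is a Banach space $X$ with the Radon--Nikod\'ym property such that
\begin{enumerate}
\item $X$ has no equivalent strictly convex norm, and no injective bounded operator into a strictly convex Banach space,
\item $X$ has no equivalent Kadec--Klee norm,
\item some norm closed subset of $X$ is not a Borel set of the weak topology.
\end{enumerate}
There is such a space of density continuum. For every cardinal $\kappa$ there is also such a space of density greater than $\kappa$ whose dual has the Radon--Nikod\'ym property.
\end{theorem}
\begin{proof}
Apply Theorems \ref{rnp}, \ref{asplund} and \ref{flat} to the genealogies given by Theorem \ref{construction}.
\end{proof}

It follows that $X$ has no Markushevich basis, because $c_0(\Gamma)$ has an equivalent strictly convex norm (\cite{Day}). By Theorem \ref{known}, $X$ does not embed into any dual space with the RNP. Property (3) was first found in $\ell_\infty$ by Talagrand \cite{Talagrand}, and it is impossible in the presence of a Kadec norm (\cite{Edgar77}).

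The arguments of Day, Partington, Bourgain and Haydon against strict convexity follow a common pattern. One extends a vector infinitely many times, so that the norm approaches an extremal value, and finds a segment on the sphere at the limit. The vectors have to admit extensions without end, and this is what the RNP forbids.

We allow only finitely many successive extensions, by means of a decreasing ordinal rank. Instead of taking the limit of a chain, we use a single new vector which extends infinitely many unrelated vectors at once. Each of these \emph{parents} is a weak limit of its children. So a child in general position has norm at least as large as each of its parents, and it attains the extremal value which the parents only approach. The underlying combinatorial structure is the following.

\begin{definition}\label{genealogy}
A genealogy is an infinite partially ordered set $(V,\leq)$ with a rank function $\rho:V\to\omega_1$ such that
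\begin{enumerate}[(i)]
\item $x<z$ implies $\rho(z)<\rho(x)$,
\item the set $\an z=\{x\in V: x\leq z\}$ of ancestors of $z$ is countable for every $z$,
\item $[x,z]=\{y\in V: x\leq y\leq z\}$ is a finite chain whenever $x\leq z$.
\end{enumerate}
It is called coherent if for every $z\in V$ and every sequence $(a_k)$ in $\an z$ there are an infinite $N\subseteq\N$ and $y\leq z$ such that
\begin{itemize}
\item $a_k\leq y$ for all $k\in N$,
\item $y\leq z'$ whenever $z'\in V$ and $a_k\leq z'$ for infinitely many $k\in N$.
\end{itemize}
\end{definition}

\begin{definition}\label{rich}
Let $V$ be a genealogy and $\lambda$ an uncountable regular cardinal. A set is small if its cardinality is less than $\lambda$. A set $H\subseteq V$ is large if for every $\beta<\omega_1$ and every small $A\subseteq V$ there is $v\in H$ with $\rho(v)>\beta$ and $\an v\cap A=\emptyset$. We say that $V$ is $\lambda$-rich if $V$ is large and the following holds.

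\noindent\underline{Given}
\begin{enumerate}[(i)]
\item an ordinal $\beta<\omega_1$,
\item pairwise disjoint sets $D_i\subseteq V$, $i\in\N$, of cardinality $\lambda$, such that the points of $D=\bigcup_iD_i$ have ranks greater than $\beta+1$ and pairwise disjoint sets of ancestors,
\item a function $\Theta$ from the finite sequences in $D$ to the small subsets of $V$,
\end{enumerate}
\underline{there are} points $x_i\in D_i$, a point $y$ and distinct points $z_n$, $n\in\N$, such that
\begin{enumerate}[(a)]
\item $\an x_i\cap\Theta(x_1,\dots,x_{i-1})=\emptyset$ for every $i$,
\item $\rho(y)=\beta+1$ and $\an y=\{y\}\cup\bigcup_i\an x_i$,
\item $\rho(z_n)=\beta$ and $\an z_n=\{z_n\}\cup\an y$ for every $n$.
\end{enumerate}
\end{definition}

In Section 2 we associate with every genealogy $V$ a Banach space $X(V)$ of density $|V|$ and prove:

\begin{reptheorem}[\ref{rnp}]
For every genealogy $V$ the space $X(V)$ has the Radon--Nikod\'ym property.
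\end{reptheorem}

The space comes from the interpolation method of Davis, Figiel, Johnson and Pe\l czy\'nski \cite{DFJP}. Its norm uses summing functionals along a well-ordering, as in the long James space of Edgar \cite{Edgar80}. Factorization does not produce the RNP in general (\cite{GJ}), and we obtain it by induction on the rank. Section 3 shows that $X(V)$ is an Asplund space when $V$ is coherent. Section 4 derives (1)--(3) of Theorem \ref{main} from richness. The required genealogies are built in Section 5:

\begin{reptheorem}[\ref{construction}]
There is an $\omega_1$-rich genealogy of cardinality continuum. For arbitrarily large regular cardinals $\lambda$ there is a coherent $\lambda$-rich genealogy of cardinality $\lambda$.
\end{reptheorem}

Attaching a new object to a countable sequence of old ones is also the basic step in the ladder families of \cite{KSS} and in the graphs of Hajnal and M\'at\'e \cite{HaMa}. Those constructions select the sequences by a diamond principle. For the first part of Theorem \ref{construction} we can simply take all sequences. For the second part we use a coloring of Shelah \cite{Shelah} to make pairs of terms determine initial segments. A similar use of colorings appears in \cite{LT}.

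Under the continuum hypothesis our first example has density $\omega_1$, the least possible. We do not know whether ZFC gives an example of density $\omega_1$, or an Asplund example of density continuum.

We follow \cite{DU,DGZ} for Banach spaces and \cite{Kunen} for set theory. We also use these conventions:
\begin{itemize}
\item Banach spaces are real and $\N=\{1,2,\dots\}$,
\item $C_x=\{z\in V:x\leq z\}$, and $\an F=\bigcup_{z\in F}\an z$ for $F\subseteq V$,
\item $c_{00}(V)$ is the space of finitely supported real functions on $V$, with unit vectors $e_v$,
\item for $u\in c_{00}(V)$ and $G\subseteq V$ we put $u(G)=\sum_{v\in G}u(v)$ and $|u|_1=\sum_{v\in V}|u(v)|$.
\end{itemize}

\section{The Radon--Nikod\'ym property from the rank function}

Throughout this section $V$ is an arbitrary genealogy.

\subsection{The spaces}

For $a,b\leq z$ let $a\vee_zb$ be the least element of the finite chain $[a,z]$ which is above $b$.

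\begin{lemma}\label{joins}
Let $a,b\leq z$.
\begin{enumerate}
\item $a\vee_zb$ is the least upper bound of $a$ and $b$ in $\an z$. If $a,b\leq y\leq z$, then $a\vee_zb=a\vee_yb$.
\item If $a\leq m\leq z$ and $b\leq m'\leq z$, where $m$ and $m'$ are incomparable, then $a\vee_zb=m\vee_zm'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every upper bound of $a$ and $b$ in $\an z$ lies in $[a,z]$, which gives (1). For (2), the point $w=a\vee_zb$ lies in both chains $[a,z]$ and $[b,z]$, so it is comparable with $m$ and with $m'$. If $w\leq m$, then $m$ and $m'$ both lie in $[b,z]$, which is impossible. So $m\leq w$, and likewise $m'\leq w$. Now apply (1).
\end{proof}

Fix any well-ordering $\prec$ of $V$. For $a,b\in V$ and an initial segment $I$ of $(V,\prec)$, possibly $\emptyset$ or $V$, we define the \emph{basic set}
\[
B(a,b,I)=\{z\in V: a,b\leq z\text{ and }a\vee_zb\in I\}.
\]
Thus $B(a,a,V)=C_a$ and $B(a,b,V)=C_a\cap C_b$. Let $\G$ consist of $V$ and all finite intersections of basic sets.

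\begin{lemma}\label{local}
Let $G\in\G$ and $x\in V$. Then $C_x\subseteq G$, or $C_x\cap G=\emptyset$, or $G\subseteq C_a$ for some $a\not\leq x$.
\end{lemma}
\begin{proof}
Suppose that $C_x\not\subseteq G$. Then some basic set $B(a,b,I)\supseteq G$ does not include $C_x$. If $a,b\leq x$, then $a\vee_zb=a\vee_xb$ for all $z\in C_x$, so this basic set is disjoint from $C_x$. Otherwise one of $a,b$ is not below $x$, and $G\subseteq C_a\cap C_b$.
\end{proof}

For $u\in c_{00}(V)$ put
\[
\|u\|_Y=\sup\{|u(G)|:G\in\G\}.
\]
This is a norm, because $u(C_x)=u(x)$ when $x$ is $\leq$-maximal in $\supp u$. Clearly $\|u\|_Y\leq|u|_1$. Let $Y$ be the completion. The family $\G$ is closed under finite intersections. Hence the restriction of functions to a set $G\in\G$ extends to a projection $P_G$ on $Y$ of norm at most one, and $P_GP_H=P_{G\cap H}$. The functional $u\mapsto u(V)$ extends to some $\sigma\in Y^*$.

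For $k\in\N$ let $b_k=2^{4^k}$, and for $u\in Y$ put
\[
\|u\|_k=\inf\{2^{-k}|w|_1+b_k\|u-w\|_Y: w\in c_{00}(V)\}.
\]
These are equivalent norms on $Y$, with
\begin{equation}\label{norms}
2^{-k}\|u\|_Y\leq\|u\|_k\leq b_k\|u\|_Y,\qquad \|w\|_k\leq2^{-k}|w|_1\quad(w\in c_{00}(V)).
\end{equation}
Let $Z$ be the $\ell_2$-sum of the spaces $(Y,\|\cdot\|_k)$, $k\in\N$. The constant sequences in $Z$ form a closed subspace. We identify it with the set of those $u\in Y$ for which
\[
\|u\|_X=\Big(\sum_{k\in\N}\|u\|_k^2\Big)^{1/2}<\infty.
\]

\begin{definition}
$X=X(V)$ is the closure of $c_{00}(V)$ in the norm $\|\cdot\|_X$.
\end{definition}

By (\ref{norms}) we have $\|e_v\|_X\leq1$ and $\|u\|_Y\leq2\|u\|_X$. If $v\neq w$, then one of the sets $C_v,C_w$ contains exactly one of the two points. So
\begin{equation}\label{separated}
\|e_v-e_w\|_X\geq1/2\quad\text{for }v\neq w,
\end{equation}
and the density of $X$ is $|V|$.

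The next lemma is the reason for the choice of $b_k$.

\begin{lemma}\label{pieces}
Let $n=4^k$ and $G,H_1,\dots,H_n\in\G$. Put $Q_l=P_{G\cap H_l}\prod_{i<l}(\Id-P_{H_i})$. Then for every $u\in X$
\[
\sum_{l\leq n}\|Q_lu\|_Y\leq2^k\|u\|_X.
\]
\end{lemma}
\begin{proof}
On $c_{00}(V)$ the operators $Q_l$ are restrictions to pairwise disjoint sets. So $\sum_l\|Q_lw\|_Y\leq|w|_1$ for $w\in c_{00}(V)$. Also $\|Q_l\|\leq2^{l-1}$ on $Y$. Therefore
\[
\sum_{l\leq n}\|Q_lu\|_Y\leq|w|_1+2^n\|u-w\|_Y\leq2^k\big(2^{-k}|w|_1+b_k\|u-w\|_Y\big).
\]
Take the infimum over $w$.
\end{proof}

\subsection{Martingales}

Fix a probability space, an increasing sequence $(\F_t)_{t\in\N}$ of finite $\sigma$-algebras, and an adapted martingale $(M_t)$ with values in the unit ball of $X$. Call a bounded operator $T$ defined on $Y$ \emph{convergent} if
\[
\E\|T(M_t-M_{t'})\|\to0\quad\text{as }t,t'\to\infty.
\]
Every bounded functional is convergent. Sums of convergent operators are convergent, and $ST$ is convergent whenever $T$ is.

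\begin{lemma}\label{criterion}
Let $G\in\G$ and let $\HH\subseteq\G$ be nonempty. Suppose that
\begin{enumerate}
\item $P_{G\cap H}$ is convergent for every $H\in\HH$,
\item every $u\in c_{00}(V)$ supported in $G$ satisfies
\[
\|u\|_Y\leq|\sigma(u)|+\sup_{H\in\HH}\|P_Hu\|_Y.
\]
\end{enumerate}
Then $P_G$ is convergent.
\end{lemma}
\begin{proof}
By continuity, (2) holds for all $u\in P_GY$. Suppose that $P_G$ is not convergent. Then there is $\delta>0$ such that $\E\|P_G(M_t-M_{t'})\|_Y>4\delta$ for some arbitrarily large $t$ and $t'$.

By recursion we find times $t_0\leq t_1\leq\dots$ and $\F_{t_n}$-measurable random sets $H_n\in\HH$, $n\geq1$, such that
\begin{equation}\label{growth}
\E\sum_{l\leq n}\|Q_lM_{t_n}\|_Y\geq n\delta .
\end{equation}
Here the random operators $Q_l$ are defined from $G,H_1,\dots,H_l$ as in Lemma \ref{pieces}.

Put $t_0=1$ and suppose that $n\geq0$ steps have been made. Let
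\[
Q=P_G\prod_{l\leq n}(\Id-P_{H_l})=P_G-\sum_{l\leq n}Q_l .
\]
This random operator takes finitely many values. By (1), every value of $P_G-Q$ is convergent, and every value of $\sigma Q$ is a functional. Hence there are $t,t'\geq t_n$ such that $\Delta=M_t-M_{t'}$ satisfies
\[
\E\|P_G\Delta\|_Y>4\delta,\qquad\E\|(P_G-Q)\Delta\|_Y<\delta,\qquad\E|\sigma(Q\Delta)|<\delta.
\]
Consider the random seminorm $q(u)=\sup_{H\in\HH}\|P_HQu\|_Y$. Applying (2) to $Q\Delta$ we get $\E q(\Delta)>2\delta$. So for one of the times $t,t'$, which we call $t_{n+1}$, we have $\E q(M_{t_{n+1}})>\delta$.

Both $Q$ and $M_{t_{n+1}}$ are constant on each atom of $\F_{t_{n+1}}$. On each atom choose $H_{n+1}\in\HH$ which almost attains the supremum defining $q$. As $Q_{n+1}=P_{H_{n+1}}Q$, we can arrange that
\[
\E\|Q_{n+1}M_{t_{n+1}}\|_Y>\delta.
\]
The operators $Q_1,\dots,Q_n$ are $\F_{t_n}$-measurable. By Jensen's inequality, the left side of (\ref{growth}) does not decrease when $M_{t_n}$ is replaced by $M_{t_{n+1}}$. This gives (\ref{growth}) for $n+1$.

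Now Lemma \ref{pieces} and (\ref{growth}) yield $4^k\delta\leq2^k$ for every $k$, a contradiction.
\end{proof}

\begin{lemma}\label{cones}
$P_{C_x}$ is convergent for every $x\in V$.
\end{lemma}
\begin{proof}
We use induction on $\rho(x)$. Fix $a\not\leq x$. We first show, by induction on the initial segment $I$ of $(V,\prec)$, that $P_{B(x,a,I)}$ is convergent. For $I=\emptyset$ this operator is zero.

Suppose that $I$ has a largest element $j$, and let $I'=I\setminus\{j\}$. The set $B(x,a,I)\setminus B(x,a,I')$ consists of those $z\in C_x\cap C_a$ for which $x\vee_za=j$. By Lemma \ref{joins} it is either empty or equal to $C_j$. In the second case $x<j$, because $a\leq j$ and $a\not\leq x$. Then $\rho(j)<\rho(x)$, so $P_{B(x,a,I)}=P_{B(x,a,I')}+P_{C_j}$ is convergent.

Suppose that $I\neq\emptyset$ has no largest element. Every finite subset of $B(x,a,I)$ is then included in $B(x,a,I')$ for a proper initial segment $I'$ of $I$. So Lemma \ref{criterion} applies to $G=B(x,a,I)$ and the family $\HH$ of all these sets $B(x,a,I')$.

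Taking $I=V$, we see that $P_{C_x\cap C_a}$ is convergent for every $a\not\leq x$. Now let $u\in c_{00}(V)$ be supported in $C_x$ and let $G\in\G$. By Lemma \ref{local}, the number $u(G)$ equals $\sigma(u)$, or $0$, or $(P_{C_a}u)(G)$ for some $a\not\leq x$. Hence Lemma \ref{criterion} applies to $C_x$ and $\HH=\{\emptyset\}\cup\{C_a:a\not\leq x\}$.
\end{proof}

\begin{theorem}\label{rnp}
For every genealogy $V$ the space $X(V)$ has the Radon--Nikod\'ym property.
\end{theorem}
\begin{proof}
Let $(M_t)$ be a martingale as above. Every member of $\G$ other than $V$ is included in some $C_a$. By Lemma \ref{cones} we may therefore apply Lemma \ref{criterion} to $G=V$ and $\HH=\{C_a:a\in V\}$. So the identity of $Y$ is convergent.

Thus $(M_t)$ converges in $L_1(Y)$ to some $M_\infty$, and $M_t=\E(M_\infty|\F_t)$. A subsequence converges almost everywhere, so $\sum_k\|M_\infty\|_k^2\leq1$ almost everywhere. Hence $(M_\infty,M_\infty,\dots)$ is a bounded function with values in $Z$. It is strongly measurable, being the pointwise limit of its truncations to finitely many coordinates. Its conditional expectations can be computed coordinatewise, and they are $(M_t,M_t,\dots)$. Conditional expectations of a Bochner integrable function along an increasing sequence of $\sigma$-algebras converge in mean. So $(M_t)$ converges in $L_1(Z)$, and hence in $L_1(X)$.
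\end{proof}

\section{Controlling the duals of separable subspaces}

The purpose of coherence is to make the pointwise limits of members of $\G$ depend on finitely many parameters.

\begin{lemma}\label{countable}
Let $V$ be a coherent genealogy and let $V_0\subseteq V$ be countable with $\an V_0=V_0$. Then the closure $K$ of $\{G\cap V_0:G\in\G\}$ in $\{0,1\}^{V_0}$ is countable.
\end{lemma}
\begin{proof}
Let $E\in K$ be nonempty, and choose $G_k\in\G$ such that $G_k\cap V_0\to E$ pointwise. Fix $z_0\in E$ and put
\[
F=\bigcap_{z\in E}\an z\subseteq\an z_0 .
\]
Coherence gives the following.
\begin{enumerate}
\item[$(*)$] Let $(a_k)$ be a sequence in $\an z_0$ such that every $z\in E$ is above all but finitely many of its terms. Then some element of $F$ is above infinitely many of its terms.
\end{enumerate}
The intervals $[a,z_0]$ are finite, so every element of $F$ is below a maximal element of $F$. By $(*)$ there are only finitely many maximal elements. Let $m_1,\dots,m_r$ list them without repetitions, where $r=0$ is allowed.

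For $i\neq j$ let $I_{ij}$ be the least initial segment of $(V_0,\prec)$ which contains the points $m_i\vee_zm_j$ for all $z\in E$. Define
\[
E'=\{z\in V_0: m_i\leq z\text{ for all }i,\text{ and }m_i\vee_zm_j\in I_{ij}\text{ for all }i\neq j\}.
\]
A countable well-ordered set has countably many initial segments, so there are countably many sets of this form. Clearly $E\subseteq E'$. It remains to prove the reverse inclusion.

Suppose that $z'\in E'\setminus E$. For all large $k$ we have $z'\notin G_k$, so there is a basic set $B_k=B(a_k,a_k',I_k)$ which includes $G_k$ and omits $z'$. Every $z\in E$ belongs to $B_k$ for all large $k$. Applying $(*)$ twice and passing to a subsequence, we may assume that $a_k\leq m_i$ and $a_k'\leq m_j$ for fixed $i,j$ and all $k$. In particular $a_k,a_k'\leq z'$.

We claim that there is $z\in E$ such that
\begin{equation}\label{compare}
a_k\vee_{z'}a_k'\preceq a_k\vee_za_k'\quad\text{for all }k.
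\end{equation}
If $i=j$, then for every $z\in E$ both sides equal $a_k\vee_{m_i}a_k'$, by Lemma \ref{joins}(1). If $i\neq j$, then the two sides equal $m_i\vee_{z'}m_j$ and $m_i\vee_zm_j$, by Lemma \ref{joins}(2). In this case $z$ exists because $m_i\vee_{z'}m_j\in I_{ij}$.

For large $k$ the right side of (\ref{compare}) lies in $I_k$, and hence so does the left side. This means that $z'\in B_k$, a contradiction.
\end{proof}

\begin{theorem}\label{asplund}
If $V$ is a coherent genealogy, then the dual of $X(V)$ has the Radon--Nikod\'ym property.
\end{theorem}
\begin{proof}
A separable subspace of $X$ is included in the closure $X_0$ of $c_{00}(V_0)$ in $X$, for some countable $V_0$ with $\an V_0=V_0$. Let $Y_0$ be the closure of $c_{00}(V_0)$ in $Y$, and let $K$ be as in Lemma \ref{countable}.

For $u\in c_{00}(V_0)$ the function $E\mapsto u(E)$ is continuous on $K$, and its supremum norm is $\|u\|_Y$. So $Y_0$ embeds isometrically into $C(K)$. As $K$ is countable, $Y_0^*$ is separable. The space $X_0$ embeds into the $\ell_2$-sum of the spaces $(Y_0,\|\cdot\|_k)$, and this sum has a separable dual. Hence $X_0$ and all its subspaces have separable duals.
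\end{proof}

\section{Rich genealogies}

We now turn to the weak topology of $X=X(V)$. For $x\in V$ and $m\in\conv\{e_z:z\in C_x\}$ define the \emph{petal} of $m$ over $x$ to be the countable set
\[
\pet_x(m)=\an(\supp m)\setminus\an x .
\]

\begin{lemma}\label{sunflower}
If the vectors $m_l\in\conv\{e_z:z\in C_x\}$, $l\in\N$, have pairwise disjoint petals over $x$, then $m_l\to e_x$ weakly in $X$.
\end{lemma}
\begin{proof}
Put $u_n=\frac1n\sum_{l\leq n}m_l-e_x$ and let $G\in\G$. In the first two cases of Lemma \ref{local} we have $u_n(G)=0$. In the third case $G\subseteq C_a$ for some $a\not\leq x$. Then $x\notin G$, and $m_l(G)\neq0$ implies $a\in\pet_x(m_l)$, which can happen for at most one $l$.

Thus $\|u_n\|_Y\leq1/n$. By (\ref{norms}) we get $\|u_n\|_k\leq\min\{2^{1-k},b_k/n\}$ for every $k$, so $\|u_n\|_X\to0$. The same holds for every subsequence of $(m_l)$, and this implies weak convergence.
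\end{proof}

For the rest of the section $V$ is $\lambda$-rich. Note that a countable union of sets which are not large is not large.

\begin{proposition}\label{baire}
Let $O_i\subseteq X$, $i\in\N$, be weakly open sets such that each set $\{v\in V:e_v\in O_i\}$ is large. Let $\beta<\omega_1$ and let $A\subseteq V$ be small. Then there are $y\in V$ and distinct $z_n\in V$, $n\in\N$, such that
\begin{enumerate}
\item $\rho(y)=\beta+1$ and $\rho(z_n)=\beta$,
\item $\an z_n=\{z_n\}\cup\an y$, and this set is disjoint from $A$,
\item $\conv\big(\{e_y\}\cup\{e_{z_n}:n\in\N\}\big)\subseteq\bigcap_iO_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $\an A=A$. By a recursion of length $\lambda$ choose pairwise disjoint sets $D_i\subseteq\{v:e_v\in O_i\}$ of cardinality $\lambda$ with the following property. The points of $D=\bigcup_iD_i$ have ranks greater than $\beta+1$, and their sets of ancestors are disjoint from each other and from $A$.

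Let $x\in D_i$. Say that a finite set $F\subseteq D$ is \emph{bad for $x$} if for every countable $T\subseteq V$ there is
\[
m\in\conv\{e_z:z\in C_x\}\setminus O_i\quad\text{such that}\quad\pet_x(m)\cap T\subseteq\an F .
\]

\begin{claim}
There is a finite set $\Phi(x)\subseteq D$ which meets every set bad for $x$.
\end{claim}
\begin{proof}[Proof of the Claim]
Suppose not. Then we can recursively choose a sequence $(F_k)$ of pairwise disjoint, possibly empty, sets bad for $x$. The sets $\an F_k$ are pairwise disjoint too. Recursively choose $m_k\notin O_i$ witnessing that $F_k$ is bad for the countable set
\[
T_k=\bigcup_{l\in\N}\an F_l\ \cup\ \bigcup_{l<k}\pet_x(m_l).
\]
Let $l<k$. A common point of $\pet_x(m_l)$ and $\pet_x(m_k)$ lies in $T_k$, and hence in $\an F_k$. So it lies in $T_l$, and hence in $\an F_l$, which is impossible. By Lemma \ref{sunflower} the vectors $m_k$ converge weakly to $e_x\in O_i$, a contradiction.
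\end{proof}

If $x\in D_i$ and $F$ is not bad for $x$, fix a countable set $T(x,F)$ such that for all $m\in\conv\{e_z:z\in C_x\}$
\begin{equation}\label{good}
\pet_x(m)\cap T(x,F)\subseteq\an F\quad\text{implies}\quad m\in O_i .
\end{equation}
Enlarging $T(x,F)$, we may assume that it contains all ancestors of its points. If $F$ is bad for $x$, put $T(x,F)=\emptyset$.

By the $\Delta$-system lemma there are $D_i'\subseteq D_i$ of cardinality $\lambda$ such that $(\Phi(x))_{x\in D_i'}$ is a $\Delta$-system with a finite root $R_i$. Remove the countable set $\bigcup_jR_j$ from every $D_i'$, and put $D'=\bigcup_iD_i'$. Now, for each $i$, a point of $D'$ belongs to $\Phi(x)$ for at most one $x\in D_i'$.

For a finite sequence $(x_1,\dots,x_{i-1})$ in $D'$ and $j\leq i$ write $F_j=\{x_1,\dots,x_{j-1}\}$. Define the countable set
\[
\Theta(x_1,\dots,x_{i-1})=\{x\in D_i':\Phi(x)\cap F_i\neq\emptyset\}\cup\bigcup_{j<i}T(x_j,F_j).
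\]
Apply Definition \ref{rich} to $\beta$, $(D_i')$ and $\Theta$, obtaining $x_i\in D_i'$, $y$ and $z_n$. These points satisfy (1). The points $y$ and $z_n$ are above $x_1\notin A$, so they are not in $A$. This gives (2).

To prove (3), fix $i$ and put $T=T(x_i,F_i)$. By condition (a) of Definition \ref{rich}, the set $F_i$ misses $\Phi(x_i)$. So $F_i$ is not bad for $x_i$, and (\ref{good}) applies. By the same condition, $\an x_j\cap T=\emptyset$ for all $j>i$. The points $y$ and $z_n$ are above $x_{i+1}\notin T$, so they are not in $T$ either. If $m$ belongs to the convex hull in (3), then
\[
\pet_{x_i}(m)\subseteq\{y\}\cup\{z_n:n\in\N\}\cup\bigcup_{j\neq i}\an x_j .
\]
Hence $\pet_{x_i}(m)\cap T\subseteq\an F_i$, and $m\in O_i$.
\end{proof}

\begin{theorem}\label{flat}
Let $V$ be a $\lambda$-rich genealogy and $X=X(V)$.
\begin{enumerate}
\item For every continuous seminorm $p$ on $X$ there are $u,u_n\in X$ such that $u_n\to u$ weakly, $\|u_n-u\|_X\geq1/2$ for all $n$, and $p$ is constant on $\conv\{u,u_1,u_2,\dots\}$.
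\item No equivalent norm on $X$ is strictly convex or Kadec--Klee, and there is no injective bounded operator from $X$ into a strictly convex space.
\item The set $\{e_v:\rho(v)\text{ is a limit ordinal}\}$ is norm closed and is not weakly Borel.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The numbers $p(e_v)$ are bounded and $V$ is large. So we can define a real number $s\geq0$ by
\[
s=\inf\big\{r\in\mathbb R:\{v:p(e_v)>r\}\text{ is not large}\big\}.
\]
The set $\{v:p(e_v)>s\}$ is a countable union of sets which are not large. Hence there are $\beta_0<\omega_1$ and a small set $A$ such that
\begin{equation}\label{upper}
p(e_v)\leq s\quad\text{whenever }\rho(v)>\beta_0\text{ and }\an v\cap A=\emptyset .
\end{equation}
The sets $O_i=\{u\in X:p(u)>s-1/i\}$ are weakly open, and each set $\{v:e_v\in O_i\}$ is large. Apply Proposition \ref{baire} to these sets, to $A$ and to $\beta=\beta_0+1$. Put $u=e_y$ and $u_n=e_{z_n}$.

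On the convex hull of these vectors we have $p\geq s$ by the proposition, and $p\leq s$ by (\ref{upper}). Since $\pet_y(u_n)=\{z_n\}$, Lemma \ref{sunflower} shows that $u_n\to u$ weakly. The estimate of the distances is (\ref{separated}).

(2) If $p$ is an equivalent norm, then by (1) one of its spheres contains the segment $[u,u_1]$. The same sphere contains a sequence which converges to $u$ weakly but not in norm. If $S$ is an injective bounded operator on $X$, apply (1) to $p(u)=\|Su\|$. Then the nontrivial segment $[Su,Su_1]$ lies on a sphere.

(3) The set is norm closed by (\ref{separated}). Identify $v$ with $e_v$ and give $V$ the weak topology inherited from $X$. Let $\mathcal U$ be the family of all subsets of $V$ which include a set of the form
\[
\bigcap_{i\in\N}H_i\setminus N,
\]
where the sets $H_i$ are open and large, and $N$ is not large. This family is closed under supersets and countable intersections. So the sets $W\subseteq V$ such that $W\in\mathcal U$ or $V\setminus W\in\mathcal U$ form a $\sigma$-algebra. It contains every open set, large or not, and hence every Borel set.

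Given $H_i$ and $N$ as above, let $\beta_0$ and $A$ witness that $N$ is not large. Apply Proposition \ref{baire} with this $A$ and a limit ordinal $\beta>\beta_0$. Both $y$ and $z_1$ belong to $\bigcap_iH_i\setminus N$. Thus every member of $\mathcal U$ contains a point of successor rank and a point of limit rank. So the set of points of limit rank is not Borel in $V$, and therefore it is not weakly Borel in $X$.
\end{proof}

\section{The construction}

Let $\lambda$ be an uncountable regular cardinal. We build a set $U=U(\lambda)$ in $\omega_1$ stages, together with a rank $\rho(v)$ and a set $\an v$ for each of its elements. At each stage we add all triples $v=(\beta,\tau,S)$, not added before, such that
\begin{itemize}
\item $\beta<\omega_1$ and $\tau<\lambda$,
\item $S=(x_i)$ is a sequence of length $0$, $1$ or $\omega$ of points added at earlier stages, called the parents of $v$,
\item $\rho(x_i)>\beta$ for all $i$, and the sets $\an x_i$ are pairwise disjoint.
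\end{itemize}
For such a triple we put $\rho(v)=\beta$ and $\an v=\{v\}\cup\bigcup_i\an x_i$. We write $x\leq v$ if $x\in\an v$.

Every countable subset of $U$ has appeared by some stage. So $U$ contains every triple as above whose parents belong to $U$.

\begin{lemma}\label{free}
$U$ is a genealogy of cardinality $\lambda^{\omega}$ with no infinite strictly decreasing sequence. If $V\subseteq U$ contains all points without parents and $\an V=V$, then $V$ is a large genealogy.
\end{lemma}
\begin{proof}
Induction on the stage shows that $\leq$ is transitive, that $\an v$ is countable, and that $x<v$ implies $\rho(v)<\rho(x)$. If $x<v$, then $x$ appeared at an earlier stage than $v$, so there are no infinite strictly decreasing sequences. Moreover, such an $x$ lies below exactly one parent $x_i$ of $v$, and $[x,v]=[x,x_i]\cup\{v\}$. By induction this is a finite chain.

Each stage adds at most $\lambda^\omega$ points. The injective sequences of parentless points of rank $1$ already give $\lambda^\omega$ points of rank $0$. The last assertion holds because there are $\lambda$ parentless points of every rank.
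\end{proof}

To obtain coherence we discard most of the points with infinitely many parents. We use the following case of the principle $\mathrm{Pr}_1(\theta^{++},\theta^{++},\theta^{++},\theta)$, which is a theorem of ZFC.

\begin{theorem}[Shelah \cite{Shelah}, see also \cite{Rinot}]\label{shelah}
Let $\theta$ be an uncountable regular cardinal and $\lambda=\theta^{++}$. There is $c:[\lambda]^2\to\lambda$ with the following property. For every $\gamma<\lambda$ and every sequence $(A_\xi)_{\xi<\lambda}$ of pairwise disjoint nonempty countable subsets of $\lambda$, there are $\xi<\eta$ such that $c(\{a,b\})=\gamma$ for all $a\in A_\xi$ and $b\in A_\eta$.
\end{theorem}

Suppose that $\theta=(2^\mu)^+$ for an infinite cardinal $\mu$, and that $\lambda=\theta^{++}$. Then $\lambda^\omega=\lambda$, so $|U|=\lambda$. Using bijections, we regard $c$ as a coloring of $[U]^2$ whose colors are the finite sequences
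\[
(\beta,\tau,x_1,\dots,x_{i-1}),\qquad\beta<\omega_1,\quad\tau<\lambda,\quad i\in\N,\quad x_1,\dots,x_{i-1}\in U.
\]
We say that $x,x'\in U$ are \emph{$\gamma$-linked} if $\an x\cap\an x'=\emptyset$ and $c(\{a,b\})=\gamma$ for all $a\leq x$ and $b\leq x'$.

\begin{lemma}\label{linked}
Let $\gamma$ be a color. Let $D,D'\subseteq U$ be disjoint sets of cardinality $\lambda$ such that the points of $D\cup D'$ have pairwise disjoint sets of ancestors. Then every point of $D$, apart from a small set of exceptions, is $\gamma$-linked with $\lambda$ points of $D'$.
\end{lemma}
\begin{proof}
Suppose that there are $\lambda$ exceptions. By the regularity of $\lambda$ we can recursively choose distinct exceptional points $x_\eta\in D$ and distinct points $x'_\eta\in D'$, for $\eta<\lambda$, so that $x'_\eta$ is not $\gamma$-linked with any $x_\xi$ for $\xi<\eta$. This contradicts Theorem \ref{shelah} applied to the sets $A_\xi=\an x_\xi\cup\an x'_\xi$.
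\end{proof}

\begin{theorem}\label{construction}
There is an $\omega_1$-rich genealogy of cardinality continuum. For arbitrarily large regular cardinals $\lambda$ there is a coherent $\lambda$-rich genealogy of cardinality $\lambda$.
\end{theorem}
\begin{proof}
For the first assertion take $V=U(\omega_1)$. By Lemma \ref{free} it is a large genealogy of cardinality $\omega_1^\omega=2^\omega$. Let $\beta$, $(D_i)$ and $\Theta$ be as in Definition \ref{rich}. A small set meets $\an x$ for only a small set of points $x\in D_i$. So we can recursively choose $x_i\in D_i$ satisfying (a). The points
\begin{equation}\label{points}
y=\big(\beta+1,0,(x_i)_{i\in\N}\big),\qquad z_n=\big(\beta,n,(y)\big)
\end{equation}
satisfy (b) and (c).

For the second assertion let $\lambda$ and $c$ be as in the paragraph following Theorem \ref{shelah}. Call a point $(\beta,\tau,(x_i)_{i\in\N})$ with infinitely many parents \emph{admissible} if
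\begin{equation}\label{admissible}
x_i\text{ and }x_j\text{ are }(\beta,\tau,x_1,\dots,x_{i-1})\text{-linked whenever }i<j .
\end{equation}
Let $V$ consist of those $v\in U(\lambda)$ for which every point of $\an v$ with infinitely many parents is admissible. By Lemma \ref{free}, $V$ is a large genealogy of cardinality $\lambda$.

\smallskip
\noindent\emph{$V$ is $\lambda$-rich.} Let $\beta$, $(D_i)$ and $\Theta$ be as in Definition \ref{rich}, and put $D_j^1=D_j$. At step $i$ we have points $x_1,\dots,x_{i-1}$ and sets $D_j^i\subseteq D_j$ of cardinality $\lambda$ for all $j\geq i$. Let $\gamma_i=(\beta+1,0,x_1,\dots,x_{i-1})$.

Choose $x_i\in D_i^i$ which satisfies (a) and which, for every $j>i$, is $\gamma_i$-linked with $\lambda$ points of $D_j^i$. By Lemma \ref{linked}, these countably many requirements exclude only a small set. For $j>i$ let $D_j^{i+1}$ be the set of points of $D_j^i$ which are $\gamma_i$-linked with $x_i$.

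The point $y$ defined by (\ref{points}) is then admissible. So $y$ and the points $z_n$ belong to $V$, and they satisfy (b) and (c).

\smallskip
\noindent\emph{$V$ is coherent.} Let $(a_k)$ be a sequence in $\an z$, where $z\in V$. If some value occurs infinitely often, we take it as $y$. So we may assume that the terms are distinct.

By Lemma \ref{free} there is a minimal $y\leq z$ which is above infinitely many terms. Each parent of $y$ is above only finitely many terms. Hence $y$ has infinitely many parents, say $y=(\beta,\tau,(x_i)_{i\in\N})$. Choose an infinite $N\subseteq\N$ and a strictly increasing sequence $(i_k)_{k\in N}$ such that $a_k\leq x_{i_k}$ for $k\in N$.

Suppose that $z'\in V$ is above $a_k$ for infinitely many $k\in N$. The same argument gives a point $y'=(\beta',\tau',(x'_i)_{i\in\N})\leq z'$, an infinite $N'\subseteq N$ and a strictly increasing sequence $(i'_k)_{k\in N'}$ such that $a_k\leq x'_{i'_k}$ for $k\in N'$. Both $y$ and $y'$ are admissible. So for $k<l$ in $N'$, condition (\ref{admissible}) gives
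\[
(\beta,\tau,x_1,\dots,x_{i_k-1})=c(\{a_k,a_l\})=(\beta',\tau',x'_1,\dots,x'_{i'_k-1}).
\]
The numbers $i_k$, $k\in N'$, are unbounded, so $y=y'$. Thus $y\leq z'$, as required.
\end{proof}

\end{document}
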